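# Bohr–Sommerfeld quantization for non-selfadjoint operators: exponential accuracy in dimension 2, and higher dimensions

Claude

*Autonomous unpublished manuscript*

*Abstract.* We show that the Bohr–Sommerfeld series of Melin and Sjöstrand for non-selfadjoint $h$-pseudodifferential operators in dimension 2 is a classical analytic symbol. It determines the eigenvalues up to $O(e^{-1/Ch})$, and the factorial bound on its coefficients is optimal. In dimension 3, for analytic $h$-independent perturbations of size $\epsilon$ of an integrable operator on the torus, we prove a Bohr–Sommerfeld rule outside a set of energies of area $O(\sqrt\epsilon)$. This bound is also optimal. In dimension $\ge4$ the rule can fail at every energy in a disc.

*Résumé.* Nous montrons qu'en dimension 2 la série de Bohr–Sommerfeld de Melin et Sjöstrand est un symbole analytique classique. En dimension 3, nous établissons une règle de quantification hors d'un ensemble d'énergies d'aire $O(\sqrt\epsilon)$. Les deux estimations sont optimales, et en dimension $\ge4$ la règle peut être en défaut sur tout un disque.

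## 0. Introduction.

Melin and Sjöstrand [MeSj] found a stable class of non-selfadjoint operators in dimension 2 whose eigenvalues in a fixed domain all obey a Bohr–Sommerfeld condition. We study how accurate this condition is, and what remains of it in higher dimensions.

Let $p(x,\xi,z)$ be bounded and holomorphic for $(x,\xi)$ in a tube around $\mathbf R^4$ and $z$ near $0\in\mathbf C$. For $z=0$ we make the assumptions of [MeSj]:

$$\Sigma:=p^{-1}(0)\cap\mathbf R^4\text{ is non-empty and connected, and }|p|\ge1/C\text{ near infinity in }\mathbf R^4,\tag{0.1}$$

$$d\,\mathrm{Re}\,p\text{ and }d\,\mathrm{Im}\,p\text{ are independent on }\Sigma,\tag{0.2}$$

$$\{\mathrm{Re}\,p,\mathrm{Im}\,p\}\text{ is small enough on }\Sigma,\text{ in terms of the other bounds.}\tag{0.3}$$

Call $z$ an eigenvalue if $P(z)=p^w(x,hD,z)$ is not bijective on $L^2(\mathbf R^2)$. By [MeSj], the complex zero set of $p(\cdot,z)$ contains a Lagrangian torus $\Gamma(z)$ near $\Sigma$ with real actions $I(z)=(I_1(z),I_2(z))$. The main theorem there says that the eigenvalues near $0$ are the solutions of

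$$\frac{I(z)}{2\pi h}=k-\theta(z;h),\qquad k\in\mathbf Z^2,\tag{BS}$$

where $\theta$ has an asymptotic expansion in $C^\infty$. This locates them modulo $O(h^\infty)$.

A *classical analytic symbol* is a series $\sum h^jg_j$ whose coefficients are holomorphic on a common complex domain, with $|g_j|\le C^{j+1}j!$. Summing over $j\le1/(eCh)$ realizes it up to an exponentially small ambiguity.

**Theorem 0.1.** *Assume (0.1)–(0.3). There are a neighborhood $\Omega$ of $0$, a vector $\theta_0\in(\frac12\mathbf Z)^2$, a classical analytic symbol $\sum_{j\ge1}h^j\theta_j$ in the variables $(\mathrm{Re}\,z,\mathrm{Im}\,z)$, and smooth functions $\theta(\cdot\,;h):\Omega\to\mathbf R^2$ with*

$$\Big|\theta(z;h)-\sum_{j<N}\theta_j(z)h^j\Big|\le C^{N+1}N!\,h^N\quad\text{for all }N,\tag{0.4}$$

*and similarly for each derivative in $z$, such that for small $h$:*

*1) $z\in\Omega$ is an eigenvalue if and only if (BS) holds.*

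*2) If $I$ is a local diffeomorphism at $0$, the eigenvalues near $0$ are simple and are given by*

$$z_k=G(2\pi h(k-\theta_0);h)+O(e^{-1/Ch}),\tag{0.5}$$

*where $G\sim I^{-1}+h^2G_2+h^3G_3+\dots$ realizes a classical analytic symbol near $I(0)$.*

In higher dimensions we work on the torus. For $\vartheta\in\mathbf R^n$, let

$$P_\vartheta=f(hD)+q^w(x,hD)$$

act on the Floquet periodic functions spanned by $e^{i\eta\cdot x/h}$, $\eta\in\mathcal L:=h(\mathbf Z^n+\vartheta)$. Here $f:\mathbf R^n\to\mathbf C$ is real-analytic. The symbol $q$ is $2\pi$-periodic in $x$ and holomorphic for $|\mathrm{Im}\,x|,|\mathrm{Im}\,\xi|<3\rho$, where $\rho\le1$, and $|q|\le\epsilon$. For $n=3$ we assume that $\liminf_{|\xi|\to\infty}|f|>0$, and that

$$f^{-1}(0)\neq\emptyset,\text{ and }d\,\mathrm{Re}\,f,\ d\,\mathrm{Im}\,f\text{ are independent on this curve,}\tag{0.6}$$

$$\mathrm{Re}\,f''(\xi)e\text{ and }\mathrm{Im}\,f''(\xi)e\text{ are independent if }e\ne0\text{ is tangent to the curve at }\xi.\tag{0.7}$$

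**Theorem 0.2.** *Let $n=3$ and assume (0.6), (0.7). There are a disc $\mathbb D$ centered at $0$ and a constant $C$, depending only on $f$ and $\rho$, with the following property. For small $\epsilon$ there are an $h$-independent compact set $Z\subset\overline{\mathbb D}$ with*

$$\mathrm{area}\,(\mathbb D\setminus Z)\le C\sqrt\epsilon,$$

*and a symbol $K(\xi;h)\sim\sum h^mK^{(m)}(\xi)$ in $C^\infty(\mathbf R^3)$ with $\|K-f\|_{C^2}\le1$, such that for $h<h(\epsilon)$ and all $\vartheta$:*

*1) Let $\mathcal B$ be the union of the open discs of radius $\mu=\exp(-h^{-1/26})$ around the points $K(\eta;h)$, $\eta\in\mathcal L$. Every eigenvalue of $P_\vartheta$ within distance $h^{1/2}$ of $Z$ lies in $\mathcal B$. A component of $\mathcal B$ that comes this close to $Z$ has diameter $O(h^{-3}\mu)$, and contains as many eigenvalues as points $K(\eta;h)$, both counted with multiplicity.*

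*2) If $z=K^{(0)}(\xi)\in Z$, the complex level set $\{f+q=z\}$ contains a Lagrangian torus with the real actions $2\pi\xi$.*

*3) There is $\delta(\epsilon)$, tending to $0$ with $\epsilon$, such that the number of eigenvalues in $\mathbb D$ differs from $h^{-3}\,\mathrm{vol}\,f^{-1}(\mathbb D)$ by at most $\delta(\epsilon)h^{-3}$, and all but $\delta(\epsilon)h^{-3}$ of them are described by 1).*

One would like to have the rule at all energies and in all dimensions. That statement is false. Say that *the rule holds at $z$* if there is $K(\cdot\,;h)$ with $\|K-f\|_{C^2}\le1$ such that every eigenvalue of $P_\vartheta$ within $h^{1/2}$ of $z$ is at distance $O(h^\infty)$ from $K(\mathcal L;h)$, uniformly in $\vartheta$.

**Theorem 0.3.** *1) There is a symbol $p$ as in Theorem 0.1, 2) with $\limsup_j(|G_j(I)|/j!)^{1/j}>0$ for all real $I$ near $I(0)$.*

*2) For $n=3$ there is an $f$ satisfying (0.6), (0.7) with the following property. For every disc $\mathbb D$ centered at $0$ there is a trigonometric polynomial $V(x)$ such that, for $q=\epsilon V$ and small $\epsilon$, the rule fails on a subset of $\mathbb D$ of area $\ge\sqrt\epsilon/C$.*

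*3) For $n\ge4$ there are a proper $f$ satisfying (0.6), a trigonometric polynomial $V(x)$ and a disc around $0$ such that, for $q=\epsilon V$ and every $\epsilon>0$, the rule fails at all points of the disc.*

A count of dimensions explains the three cases. A resonance $k\cdot\nabla f=0$ consists of two real conditions, while the level sets of $f$ have dimension $n-2$. For $n=2$ there are no resonances at regular points, for $n=3$ most level curves avoid them, and for $n\ge4$ a level set can meet them in a stable way.

Exponentially accurate Bohr–Sommerfeld rules are known in dimension 1. See Duraffour [Du] for selfadjoint operators, and Hitrik–Zworski [HiZw], Deleporte–Le Floch [DeLF] and Réguer [Re] for non-selfadjoint ones. In dimension 2, [MeSj] was continued by Hitrik, Sjöstrand and Vũ Ngọc [HiSj], [HiSjVu], with errors $O(h^\infty)$. Graffi and Villegas-Blas [GrVi] obtained an exact quantization formula, by a normal form uniform in $h$, for a special class of perturbations of a harmonic oscillator with complex frequencies. We know of no earlier rule like Theorem 0.2 for non-integrable non-selfadjoint operators in dimension 3. We do not remove (0.3), Theorem 0.2 is proved only on the torus, and the exponent $1/26$ is not meant to be sharp.

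The geometry in dimension 2 is taken from [MeSj]. The iterations and the measure estimate follow classical KAM theory, see [Pö], and the passage from one scale to the next is in the spirit of Fröhlich–Spencer [FrSp]. Two further ingredients are used. One is a graded algebra, serving the same purpose as the norms of Boutet de Monvel–Krée and Sjöstrand [Sj], in which the quantum iteration obeys the classical estimates. The other is a comparison lemma that tolerates exponentially large conjugations. The counterexamples rest on the insensitivity of localized states to an imaginary gauge field, noticed by Hatano–Nelson [HaNe].

*Contents of the paper:*

1. Graded symbols and a normal form.
2. Realization by matrices and comparison of spectra.
3. Reduction to a lattice in dimension 2.
4. Grushin problem and proof of Theorem 0.1.
5. The three-dimensional case.
6. Examples.

## 1. Graded symbols and a normal form.

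Fix a non-empty compact set $\mathcal S\subset\mathbf R^n$ and $h_0>0$. Put $d(\xi)=\mathrm{dist}(\xi,\mathcal S)$ for $\xi\in\mathbf C^n$, and

$$\mathcal D_N(r)=\{(\xi,h)\in\mathbf C^n\times\mathbf C;\ d(\xi)+N|h|<r,\ |h|<h_0\}.$$

A *graded symbol* is a family $a=(a_{N,k})$, with $N\in\mathbf N$, $k\in\mathbf Z^n$, $|k|\le N$, of holomorphic functions on $\mathcal D_N(r)$. It stands for $\sum a_{N,k}(\xi,h)e^{ik\cdot x}$, and $N$ is called the degree. Define

$$\|a\|_{\rho,r}=\sum_{N,k}e^{\rho N}\sup_{\mathcal D_N(r)}|a_{N,k}|,\qquad (ab)_{N,m}=\sum_{\substack{N'+N''=N\\k+l=m}}a_{N',k}(\xi+hl,h)\,b_{N'',l}(\xi,h).$$

If $(\xi,h)\in\mathcal D_{N'+N''}(r)$ and $|l|\le N''$, then $(\xi+thl,h)\in\mathcal D_{N'}(r)$ for $0\le t\le1$. So the product is well defined and we have a Banach algebra.

Put $\Delta_ku=(u(\xi+hk,h)-u(\xi,h))/h$ and $\mathrm{ad}_ab=[a,b]:=h^{-1}(ab-ba)$. The general term of this bracket is

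$$(\Delta_la_{N',k})\,b_{N'',l}-(\Delta_kb_{N'',l})\,a_{N',k}.\tag{1.1}$$

**Lemma 1.1.** *With $\beta=2\|a\|_{\rho,r}/(\sigma\delta)$, we have $\|\mathrm{ad}_a^mb\|_{\rho-2\sigma,r-2\delta}\le m!\,\beta^m\|b\|_{\rho,r}$.*

**Proof.** Let $\rho'+\sigma'\le\rho-\sigma$ and $r'+\delta'\le r-\delta$. Apply Cauchy's inequality in (1.1), together with $|l|\le e^{\sigma'N''}/(e\sigma')$ and $|k|\le e^{\sigma N'}/(e\sigma)$. This gives

$$\|[a,b]\|_{\rho',r'}\le\Big(\frac1{e\sigma'\delta}+\frac1{e\sigma\delta'}\Big)\|a\|_{\rho,r}\|b\|_{\rho'+\sigma',r'+\delta'}.$$

Use this $m$ times with $\sigma'=\sigma/m$, $\delta'=\delta/m$, and note that $(m/e)^m\le m!$. $\#$

**Proposition 1.2.** *Let $0<\sigma\le\min(1,\rho/2)$ and $L\le\infty$. Let $K$ be a bounded symbol of degree $0$ with $|\Delta_kK|\ge\gamma|k|$ on $\mathcal D_N(r)$ for $0<|k|\le N\le L$, and let*

$$\|R\|_{\rho,r}\le\epsilon\le2^{-12}\gamma\sigma r.$$

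*There are symbols $a_0,a_1,\dots$ with the following properties. Put $q_0=K+R$, $q_{\nu,t}=e^{t\,\mathrm{ad}_{a_\nu}}q_\nu$ and $q_{\nu+1}=q_{\nu,1}$. Then, in the norm $\|\cdot\|_{\rho-\sigma,r/2}$ and for $0\le t\le1$,*

$$\sum\|a_\nu\|\le3\epsilon/\gamma,\qquad\|q_{\nu,t}-K\|\le4\epsilon,\qquad q_\nu\to K+R',$$

*where $R'_{N,k}=0$ for $k\ne0$, $N\le L$. Holomorphic dependence on parameters is preserved.*

**Proof.** Put $\sigma_\nu=2^{-\nu-2}\sigma$, $\delta_\nu=2^{-\nu-3}r$ and $\epsilon_\nu=8^{-\nu}\epsilon$. Let $\|\cdot\|_\nu$ be the norm with parameters $\rho-2\sum_{i<\nu}\sigma_i$ and $r-2\sum_{i<\nu}\delta_i$. Write $\langle R\rangle$ for the part of $R$ with $k=0$.

We first compute modulo the ideal of terms of degree $>L$. Assume that

$$q_\nu=K+Z_\nu+R_\nu,\qquad Z_\nu=\sum_{i<\nu}\langle R_i\rangle,\qquad\|R_i\|_i\le\epsilon_i\ \ (i\le\nu).$$

On symbols with $\langle a\rangle=0$, the map $a\mapsto[K,a]$ multiplies $a_{N,k}$ by $\Delta_kK$, so it is bijective. By (1.1) and Cauchy's inequality,

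$$\|[Z_\nu,a]\|_\nu\le\gamma^{-1}\sum_{i<\nu}\frac{\epsilon_i}{2\delta_i}\,\|[K,a]\|_\nu\le\tfrac12\|[K,a]\|_\nu.$$

A Neumann series therefore solves

$$[K+Z_\nu,a_\nu]=R_\nu-\langle R_\nu\rangle,\qquad\langle a_\nu\rangle=0,\tag{1.2}$$

with $\|[K,a_\nu]\|_\nu\le2\epsilon_\nu$ and $\|a_\nu\|_\nu\le2\epsilon_\nu/\gamma$. We take $a_\nu$ of degree $\le L$. The constant in Lemma 1.1 is $\beta_\nu\le4\epsilon_\nu/(\gamma\sigma_\nu\delta_\nu)\le2^{-5-\nu}$. The new remainder is

$$R_{\nu+1}=\sum_{m\ge1}\mathrm{ad}_{a_\nu}^m\Big(\frac{R_\nu}{m!}-\frac{R_\nu-\langle R_\nu\rangle}{(m+1)!}\Big),$$

and $\|R_{\nu+1}\|_{\nu+1}\le4\beta_\nu\epsilon_\nu\le\epsilon_{\nu+1}$. This closes the induction.

For the full symbols, Lemma 1.1 gives

$$\|q_{\nu,t}-K\|_{\nu+1}\le(1-\beta_\nu)^{-1}(\|q_\nu-K\|_\nu+2\epsilon_\nu).$$

Hence these norms are at most $\frac{16}{15}\cdot\frac{23}7\epsilon<4\epsilon$. In the same way $\|q_{\nu+1}-q_\nu\|_{\nu+1}=O(\beta_\nu\epsilon+\epsilon_\nu)$, so $q_\nu$ converges. $\#$

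We shall need the first two coefficients $a^{(0)},a^{(1)}$ in the Taylor expansion in $h$ of $\sum a_{N,k}e^{ik\cdot x}$. We have $[a,b]^{(0)}=-i\{a^{(0)},b^{(0)}\}$. So at $h=0$ each step composes the symbol with the time one flow of $-ia_\nu^{(0)}$. By Cauchy's inequality this flow maps the $(\nu+1)$-th domain into the $\nu$-th. A subsequence of the compositions converges, and we obtain a holomorphic exact canonical transformation $\kappa$ on $\{|\mathrm{Im}\,x|<\rho-\sigma,\ d(\xi)<r/2\}$ with

$$(K+R)^{(0)}\circ\kappa=(K+R')^{(0)},\qquad\kappa(x,\xi)-(x,\xi)=\Big(O\big(\tfrac\epsilon{\gamma r}\big),O\big(\tfrac\epsilon{\gamma\sigma}\big)\Big).\tag{1.3}$$

The subprincipal symbol $\mathrm{sub}\,a=a^{(1)}+\frac i2\partial_x\cdot\partial_\xi a^{(0)}$ satisfies

$$i\,\mathrm{sub}[a,b]=\{a^{(0)},\mathrm{sub}\,b\}+\{\mathrm{sub}\,a,b^{(0)}\}.$$

Let $L=\infty$, and suppose that $K+Z_\nu$ and $R_\nu$ have vanishing subprincipal symbols. Then (1.2) gives $\{(K+Z_\nu)^{(0)},\mathrm{sub}\,a_\nu\}=0$. Since $\mathrm{sub}\,a_\nu$ has mean value zero and there are no resonances, it vanishes, and so does $\mathrm{sub}\,R_{\nu+1}$. Thus

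$$L=\infty,\quad\mathrm{sub}\,K=\mathrm{sub}\,R=0\quad\Longrightarrow\quad(K+R')^{(1)}=0.\tag{1.4}$$

The next lemma converts the grading into factorial bounds.

**Lemma 1.3.** *Let $g_N$, $N\ge N_0$, be holomorphic for $|h|<c/N$, with $g_{N_0}$ bounded and $g_N-g_{N-1}=O(e^{-\rho N})$. Then the Taylor coefficients of $g_N$ have limits $g^{(m)}$, with $|g^{(m)}|\le C^{m+1}m!$. For small $h>0$ and $N(h)=\lfloor c/2h\rfloor$,*

$$\Big|g_{N(h)}(h)-\sum_{m<M}g^{(m)}h^m\Big|\le C^{M+1}M!\,h^M\quad\text{for all }M.$$

**Proof.** The $m$-th coefficient of $g_N-g_{N-1}$ is $O(e^{-\rho N})(N/c)^m$. For $N\le N(h)$, its Taylor remainder of order $M$ is $O(e^{-\rho N})(Nh/c)^M$. For $N>N(h)$, its Taylor polynomial of degree $<M$ is $O(e^{-\rho N})(2Nh/c)^M$. Now use $\sum_Ne^{-\rho N}N^M\le C^{M+1}M!$. $\#$

## 2. Realization by matrices and comparison of spectra.

Now $h>0$ is real and $\mathcal L$ is a translate of $h\mathbf Z^n$. For matrices indexed by a subset of $\mathcal L$, put

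$$|B|_\rho=\sum_ke^{\rho|k|}\sup_\eta|B_{\eta+hk,\eta}|.$$

This norm is submultiplicative. It bounds the $\ell^2$ operator norm of $e^{-\rho w/h}Be^{\rho w/h}$ for every 1-Lipschitz function $w$.

For $X\subset\mathcal L\cap\{d\le r/4\}$, the *realization at radius $r$* of a graded symbol is the matrix on $\ell^2(X)$ given by

$$M(a)_{\eta+hk,\eta}=\sum_{N\le r/8h}a_{N,k}(\eta,h).$$

Clearly $|M(a)|_\rho\le\|a\|_{\rho,r/2}$.

**Proposition 2.1.** *In the situation of Proposition 1.2, let $M=M(K+R)$, $M'=M(K+R')$, $\alpha=3\epsilon/\gamma$ and $0<\rho'\le\rho-\sigma$. Let $\chi$ be the indicator function of a subset of $X$ at distance $\ge r/8$ from $\mathcal L\setminus X$. There is a matrix $U$, holomorphic in any parameters, with $|U^{\pm1}|_{\rho'}\le e^{\alpha/h}$ and*

$$\|(M'U-UM)\chi\|+\|(MU^{-1}-U^{-1}M')\chi\|\le Ce^{(4\alpha-\rho'r/8)/h}.$$

*Here $C$ depends only on $\sup|K|+\epsilon$.*

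**Proof.** Let $w(\eta)=\min(r/8,\mathrm{dist}(\eta,\mathcal L\setminus X))$. In the column $\eta$ of $M(a)M(b)-M(ab)$, all terms of total degree $N<w(\eta)/h$ cancel. Hence

$$\|(M(a)M(b)-M(ab))e^{\rho'w/h}\|\le\|a\|_{\rho',r/2}\|b\|_{\rho',r/2}.$$

Put $A_\nu=M(a_\nu)$ and $U_{\nu,t}=e^{tA_\nu/h}e^{A_{\nu-1}/h}\cdots e^{A_0/h}$, and let $U$ be the limit as $\nu\to\infty$. All these matrices and their inverses have $|\cdot|_{\rho'}\le e^{\alpha/h}$. We have

$$\partial_t\big(U_{\nu,t}^{-1}M(q_{\nu,t})U_{\nu,t}\big)=h^{-1}U_{\nu,t}^{-1}E_{\nu,t}U_{\nu,t},\qquad\|E_{\nu,t}e^{\rho'w/h}\|\le C\|a_\nu\|.$$

Integrating in $t$ and summing over $\nu$ gives $\|(U^{-1}M'U-M)e^{\rho'w/h}\|\le Ce^{3\alpha/h}$. Multiply by $U$ on the left or by $U^{-1}$ on the right, and use that $w=r/8$ on the support of $\chi$. $\#$

The following lemma expresses decay in the elliptic region.

**Lemma 2.2.** *Let $M=D+B$ on $\ell^2(X)$, with $D$ diagonal and possibly unbounded, and $|B|_\rho\le1$. Let $Y\subset X$ be finite and $\pi=1_{X\setminus Y}$. Assume that $|D|\ge m$ on $X\setminus Y$, where $0<m\le1$, and that $|BD^{-1}\pi|_\rho\le\frac12$. Let $\chi$ be the indicator function of a finite set containing all points of $X$ within distance $\delta$ of $Y$. Then $M$ is Fredholm of index $0$, and*

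$$1-\chi=FM+E,\qquad F=F\pi,$$

*with $\|F\|+\|MF\|\le C/m$ and $\|E\|+\|ME\|\le Cm^{-1}e^{-\rho\delta/h}$. If $M$ depends holomorphically on a parameter, so does $F$.*

**Proof.** By a Neumann series, $\pi M\pi$ has an inverse $J$ on $\ell^2(X\setminus Y)$, with $|DJ|_\rho\le2$ and $|J|_\rho\le2/m$. This gives the Fredholm property. Multiply the identity $\pi=J\pi M-J\pi B1_Y$ by $1-\chi$. $\#$

**Lemma 2.3.** *Let $M,M'$ act on $\ell^2(X),\ell^2(X')$, and let $\chi$ be supported in $X\cap X'$. Let $b,R\ge1$, and let $\tau b^{11}R^3$ be smaller than a suitable absolute constant. For $z$ in an open set $\mathcal O$, assume that Lemma 2.2 applies to $M-z$ with*

$$\|F\|,\ \|1-(M-z)F\|\le b,\qquad\|E\|,\ \|(M-z)E\|\le\tau,$$

*and likewise to $M'-z$. Assume that $U:\ell^2(X)\to\ell^2(X')$ and $V:\ell^2(X')\to\ell^2(X)$ have norms $\le b$ and satisfy*

$$VU\chi=\chi,\quad UV\chi=\chi,\qquad\|(M'U-UM)\chi\|,\ \|(MV-VM')\chi\|\le\tau.$$

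*1) If $z\in\mathcal O$ and $\|(M'-z)^{-1}\|\le R$, then $\|(M-z)^{-1}\|\le4b^3R$.*

*2) Let $\mathcal O_1\Subset\mathcal O$ be a finite union of discs, with boundary of length $\le1$, and let the bound in 1) hold on $\partial\mathcal O_1$. Then $M$ and $M'$ have the same number of eigenvalues in $\mathcal O_1$.*

**Proof.** Put $S=U\chi$ and $G(z)=U(1-(M-z)F(z))$. Then

$$1=VS+F(M-z)+E,\qquad(M'-z)S=G(M-z)+O(b\tau).\tag{2.1}$$

Hence $\|u\|\le2b^3R\|(M-z)u\|+O(b^2R\tau)\|u\|$. Since the index is $0$, this proves 1).

Let $\Pi,\Pi'$ be the spectral projections for $\mathcal O_1$, and $R_1=4b^3R$. Multiply the first identity in (2.1) by $(M-z)^{-1}$ and integrate over $\partial\mathcal O_1$. Since $F$ is holomorphic, $(1-VS)\Pi=O(\tau R_1)$. The second identity gives

$$S(M-z)^{-1}=(M'-z)^{-1}G(z)+O(b\tau R_1^2).$$

The function $(1-\Pi')(M'-z)^{-1}G(z)$ is holomorphic in $\mathcal O_1$, so $(1-\Pi')S\Pi=O(b\tau R_1^3)$. Thus

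$$\Pi=V\Pi'S\Pi+O(b^2\tau R_1^3),$$

and $\Pi'S$ is injective on the range of $\Pi$. Therefore $\mathrm{rank}\,\Pi\le\mathrm{rank}\,\Pi'$. The opposite inequality follows by symmetry. $\#$

## 3. Reduction to a lattice in dimension 2.

We recall the facts from [MeSj] that we use. Equation numbers refer to the arXiv version.

**(A)** (Sections 1, 3 and 6.) After a metaplectic transformation, $P(z)$ acts on the space $H_\Phi$ of entire functions in $L^2_\Phi=L^2(\mathbf C^2,e^{-2\Phi/h})$, and is Fredholm of index $0$ there. The weight $\Phi$ is smooth and uniformly strictly plurisubharmonic, with bounded derivatives of order $\ge2$. Put $\xi(x)=\frac2i\partial_x\Phi$, and denote the transformed symbol again by $p$. Then $p(x,\xi(x),0)$ is bounded away from $0$ at infinity, and vanishes only on the totally real torus $\Gamma_x:=\pi_x\Gamma(0)$. Finally,

$$Pu(x)=(2\pi h)^{-2}\iint e^{i(x-x')\cdot\xi/h}\,p\big(\tfrac{x+x'}2,\xi,z\big)u(x')\,dx'd\xi\tag{3.1}$$

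along the contour $\xi=\int_0^1\xi(tx+(1-t)x')dt+\frac iC\,\overline{(x-x')}/\langle x-x'\rangle$.

**(B)** ((6.47)–(6.49).) Near $\Gamma_x$ there is a multivalued holomorphic function $\phi$ with real periods $I_j(0)$, such that $p(x,\phi'(x),0)=0$ and $\Phi+\mathrm{Im}\,\phi\asymp\mathrm{dist}(x,\Gamma_x)^2$.

**(C)** ((6.52), (6.53), Theorem B.6.) There is a parametrization $y\mapsto x(y)$ of $\Gamma_x$ by $(\mathbf R/2\pi\mathbf Z)^2$ in which

$$p'_\xi(x,\phi'(x),0)\cdot\partial_x=A(y)\,\omega\cdot\partial_y.$$

Here $A\neq0$, and $\omega_1,\omega_2\in\mathbf C$ are independent over $\mathbf R$. The parametrization is real-analytic, since it is obtained from elliptic equations and flows with analytic data. We extend it biholomorphically to a strip.

**(D)** (Section 1, and the discussion after (6.7).) All Lagrangian tori in $p(\cdot,z)^{-1}(0)$ that are $C^1$-close to $\Gamma(0)$ and have real actions have the same actions $I(z)$.

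By (3.1), the kernel of $e^{-\Phi/h}Pe^{\Phi/h}$ is $O(h^{-2})\exp(-|x-x'|^2/Ch\langle x-x'\rangle)$. Since the same formula with $p=1$ reproduces $u$, we get $Pu=p(x,\xi(x),z)u+O(h^{1/2})\|u\|$ in $L^2_\Phi$. So for every neighborhood $\mathcal V$ of $\Gamma_x$, and for $|z|$ and $h$ small depending on $\mathcal V$,

$$\|u\|\le C_{\mathcal V}\big(\|Pu\|+\|u\|_{L^2_\Phi(\mathcal V)}\big).\tag{3.2}$$

Define

$$Wu(y)=(A(y)\det x'(y))^{1/2}\,e^{-i\phi(x(y))/h}\,u(x(y)).$$

The square root has multipliers $e^{-2\pi i\theta_{0,j}}=\pm1$, which defines $\theta_0\in(\frac12\mathbf Z)^2$. Hence

$$Wu=\sum_{\eta\in\mathcal L}v_\eta e_\eta,\qquad e_\eta=e^{i\eta\cdot y/h},\qquad\mathcal L=h(\mathbf Z^2-\theta_0)-I(0)/2\pi.$$

The new weight $\Psi(y)=(\Phi+\mathrm{Im}\,\phi)(x(y))$ satisfies $c|\mathrm{Im}\,y|^2\le\Psi\le C_1|\mathrm{Im}\,y|^2$ on a strip $|\mathrm{Im}\,y|\le2t_1$. Put

$$g(\eta)=\sup_{0\le t\le t_1}(t|\eta|-2C_1t^2)\ge c\min(|\eta|^2,|\eta|).$$

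We have $|Wu|\le Ch^{-1}e^{\Psi/h}\|u\|$. Shifting the Fourier integral to $|\mathrm{Im}\,y|=2t$ gives

$$|v_\eta|\le Ch^{-1}e^{-2g(\eta)/h}\|u\|.\tag{3.3}$$

Let $P_{\rm loc}$ be given by (3.1) with the contour $\xi=\xi(x)+iC_2\overline{(x-x')}$, $|x-x'|\le d_0$. We take $C_2$ large and then $d_0$ small. By Stokes' formula, $Pu-P_{\rm loc}u=O(e^{-c/h})e^{\Phi/h}\|u\|$ near $\Gamma_x$.

Put $Q=A^{-1}WP_{\rm loc}W^{-1}$. For real $y$, its kernel is $O(h^{-2})e^{-2C_1|\mathrm{Im}\,y'|^2/h}$ and is supported in $|\mathrm{Im}\,y'|\le t_1$. Hence

$$|Qe_\eta(y)|\le Ch^{-2}e^{g(\eta)/h},\qquad y\text{ real},\ \eta\in\mathcal L.\tag{3.4}$$

For $\eta=0$ and real $y$, the phase in $Qe_\eta$ has a non-degenerate critical point at $x'=x$, $\xi=\phi'(x)$. Its imaginary part on the contour is $\ge|x-x'|^2$. We can therefore apply analytic stationary phase with parameters [Sj, sections 2 and 4]. It gives $0<\rho\le1$ and a classical analytic symbol $q\sim\sum h^mq^{(m)}(y,\eta,z)$, defined for $|\mathrm{Im}\,y|,|\eta|,|z|<3\rho$, whose realization satisfies

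$$Qe_\eta=\big(q+O(e^{-c/h})\big)e_\eta.\tag{3.5}$$

We take $\rho$ much smaller than $t_1$. By (B) and (C),

$$q^{(0)}=\omega\cdot\eta+O(|\eta|^2+|z|).$$

Also $\mathrm{sub}\,q=0$. Indeed, $Q$ arises from $P$ by conjugation with $e^{i\phi/h}$, a change of variables on half-densities, and multiplication on both sides by $A^{-1/2}$. Each operation preserves the vanishing of the subprincipal symbol.

We regard $q$ as a graded symbol, with $\mathcal S=\{0\}$, by giving the $k$-th Fourier coefficient of $h^mq^{(m)}$ the degree $m+\lceil|k|\rceil$. On $\mathcal D_N(r)$ with $N\ge m\ge1$ we have $m!\,|h|^m\le h_0r^{m-1}$. So there is a small $s>0$ such that

$$\|q-\omega\cdot\xi\|_{2\rho,r}\le C(r^2+|z|+h_0),\qquad0<r\le s.\tag{3.6}$$

For $|\mathrm{Im}\,y|\le\rho$ and $|\eta|\le s/4$, (3.5) remains true with $q$ replaced by the sum of its terms of degree $\le s/8h$.

We fix $s$. Next we take $r$ much smaller than $s$ and $h_0=r^2$, and finally $|z|<z_1(r)\le r^2$ and $h<h(r)$. The constants $c,C$ in exponents will be independent of $r$. Thus factors $e^{Cr^2/h}$ are absorbed by errors $e^{-cr/h}$.

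Let $M^s$ be the realization of $q$ at radius $s$ on $X^s=\mathcal L\cap\{|\eta|\le s/4\}$. Let $M$ be its realization at radius $r$ on $X=\mathcal L\cap\{|\eta|\le r/4\}$. Let $\chi$ be the indicator function of $|\eta|\le r/8$. Then $(M^s-M)\chi=O(e^{-cr/h})$.

**Proposition 3.1.** *There are $z$-independent operators $\mathcal F,\mathcal F':H_\Phi\to\ell^2(X^s)$ and $T,T':\ell^2(X)\to H_\Phi$, of norm $\le e^{Cr^2/h}$, such that*

$$\mathcal F'P=M^s\mathcal F+O(e^{-c/h}),\tag{3.7}$$

$$\mathcal FT,\ \mathcal F'T'=1+O(e^{-c/h}),\qquad PT\chi=T'M\chi+O(e^{-cr/h}),\tag{3.8}$$

$$\|u\|\le e^{Cr^2/h}(\|Pu\|+\|\mathcal Fu\|).\tag{3.9}$$

**Proof.** Let $\mathcal Fu$ and $\mathcal F'u$ be the Fourier coefficients of $Wu$ and $A^{-1}Wu$ with index in $X^s$. On the real torus, $A^{-1}WPu=\sum v_\eta Qe_\eta+O(e^{-c/h})\|u\|$. The terms with $\eta\notin X^s$ contribute $O(e^{-c/h})\|u\|$, by (3.3) and (3.4). Applying (3.5) to the other terms gives (3.7).

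For $|\mathrm{Im}\,y|<r^2$, (3.3) gives $|Wu|\le e^{Cr^2/h}\|\mathcal Fu\|+O(e^{-c/h})\|u\|$. Inserting this in (3.2) gives (3.9).

Identify $v\in\ell^2(X)$ with $\sum v_\eta e_\eta$. Let $\psi$ be a cutoff supported in $|\mathrm{Im}\,y|<2t_1$ and equal to $1$ for $|\mathrm{Im}\,y|\le t_1$. With $\Pi_\Phi$ the orthogonal projection onto $H_\Phi$, put

$$Tv=\Pi_\Phi\psi W^{-1}v,\qquad T'v=\Pi_\Phi\psi W^{-1}Av.$$

For $\eta\in X$ we have $|e_\eta|e^{-\Psi/h}\le\exp((r|\mathrm{Im}\,y|-c|\mathrm{Im}\,y|^2)/h)$. This is $\le e^{Cr^2/h}$ everywhere, and $\le e^{-c/h}$ for $|\mathrm{Im}\,y|\ge\rho/2$. The norm bounds follow. By Hörmander's $L^2$ estimate for $\bar\partial$, omitting $\Pi_\Phi$ causes only an error $O(e^{-c/h})\|v\|$. This gives the first part of (3.8).

For the second part, let $v=\chi v$. Outside $|\mathrm{Im}\,y|\le\rho$, both $PTv$ and $T'Mv$ are $O(e^{-c/h})\|v\|$, by the kernel bound for $P$. Inside, we apply (3.5). The terms of degree $\le r/8h$ give $Mv$. By (3.6) at radius $s$, the others contribute $O(e^{-\rho r/8h})|v_\eta e_\eta|$ for each $\eta$. $\#$

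## 4. Grushin problem and proof of Theorem 0.1.

We have $|\omega\cdot k|\ge\gamma|k|$ for some $\gamma>0$. By (3.6), Proposition 1.2 applies to $\omega\cdot\xi+(q-\omega\cdot\xi)$, with $L=\infty$ and $\epsilon=Cr^2$. Put

$$K_N(\xi,z,h)=\omega\cdot\xi+\sum_{N'\le N}R'_{N',0},\qquad K(\xi,z)=K_{\lfloor r/8h\rfloor}(\xi,z,h).$$

Proposition 2.1 gives $U(z)$, with $|U^{\pm1}|_\rho\le e^{Cr^2/h}$, which intertwines $M$ and $M'=\mathrm{diag}\,K(\eta,z)$ on the range of $\chi$, up to $O(e^{-cr/h})$.

Since $K-\omega\cdot\xi=O(r^2)$ for $|\xi|<3r/8$, Cauchy's inequality gives

$$|K(\xi,z)-K(\xi',z)|\ge3c_1|\xi-\xi'|\quad\text{for real }\xi,\xi'\text{ with }|\xi|,|\xi'|\le r/4.\tag{4.1}$$

So the sets $\Omega_\eta=\{|z|<z_1;\ |K(\eta,z)|<c_1h\}$, $\eta\in X$, are disjoint. They are empty unless $\eta=O(r^2)$.

As in [MeSj, section 6 and its appendix A], the multiplicity of an eigenvalue is the order of vanishing of $E_{-+}$ in a well-posed holomorphic Grushin problem.

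**Proposition 4.1.** *Every eigenvalue with $|z|<z_1$ satisfies $|K(\eta,z)|<c_1h/2$ for some $\eta\in X$. On $\Omega_\eta$ there is a holomorphic function $\tau_\eta=O(e^{-cr/h})$ such that the eigenvalues in $\Omega_\eta$, with multiplicities, are the zeros of $K(\eta,\cdot)+\tau_\eta$.*

**Proof.** Let $z\in\Omega_\eta$. Let $\delta_\eta$ be the basis vector at $\eta$, and put $v_0=\chi U^{-1}\delta_\eta$ and $Y=\mathcal L\cap\{|\cdot|\le r/16\}$. Since $\eta=O(r^2)$, the vector $U^{-1}\delta_\eta$ is $O(e^{-cr/h})$ outside $Y$. Hence

$$Uv_0=\delta_\eta+O(e^{-cr/h}),\qquad Mv_0=K(\eta,z)v_0+O(e^{-cr/h}).\tag{4.2}$$

Consider the problem

$$Pu+u_-T'v_0=w,\qquad(U\chi\mathcal Fu)_\eta=w_+.\tag{4.3}$$

Put $\mathcal E=\|w\|+|w_+|+e^{-cr/h}(\|u\|+|u_-|)$, with $c$ small, and write $\lesssim$ for inequalities up to a factor $e^{Cr^2/h}$. With $v=\mathcal Fu$, (3.7) and (3.8) give $\|M^sv+u_-v_0\|\lesssim\mathcal E$.

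Lemma 2.2 applies to $M^s$, with diagonal part $\omega\cdot\eta'$, the set $Y$ and $\delta=r/16$. Indeed, the entry of $B$ at $(\eta'+hk,\eta')$ is at most $b_k(|\eta'|^2+r^2)$, where $\sum e^{\rho|k|}b_k\le C$. So $|BD^{-1}\pi|_\rho=O(s+r)$. Since $F=F\pi$ and $\pi v_0=O(e^{-cr/h})$, we get $\|(1-\chi)v\|\lesssim\mathcal E$.

It follows that $\|M\chi v+u_-v_0\|\lesssim\mathcal E$. Applying $U$, we obtain

$$\|M'U\chi v+u_-\delta_\eta\|\lesssim\mathcal E.$$

The component of $U\chi v$ at $\eta$ is $w_+$. The other diagonal entries of $M'$ have modulus $\ge c_1h$, by (4.1). Hence $\|v\|+|u_-|\lesssim\mathcal E$, and (3.9) gives $\|u\|\lesssim\mathcal E$. Absorbing the last term of $\mathcal E$, we find

$$\|u\|+|u_-|\lesssim\|w\|+|w_+|.\tag{4.4}$$

The index is $0$, so (4.3) is well posed. It depends holomorphically on $z$.

By (3.8) and (4.2), the pair $u=Tv_0$, $u_-=-K(\eta,z)$ solves (4.3) with $(w,w_+)=(0,1)$, up to $O(e^{-cr/h})$. By (4.4), $E_{-+}=-K(\eta,z)+O(e^{-cr/h})$. This proves the second statement.

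If $|K(\eta,z)|\ge c_1h/2$ for all $\eta\in X$, the same argument without $u_-$ and $w_+$ gives $\|u\|\lesssim\|Pu\|$. Then $z$ is not an eigenvalue. $\#$

**Proof of Theorem 0.1.** For $N\ge1/r$, the function $K_N$ is holomorphic for $|\xi|<r/4$, $|z|<r^2$, $|h|<r/4N$. There $K_N-\omega\cdot\xi=O(r^2)$ and $K_N-K_{N-1}=O(e^{-\rho N})$.

Put $K_N^*(\xi,z^*,h)=\overline{K_N(\bar\xi,\overline{z^*},\bar h)}$. The map $\xi\mapsto(\omega\cdot\xi,\bar\omega\cdot\xi)$ is invertible on $\mathbf C^2$. By the contraction principle, the system $K_N=K_N^*=0$ has a unique solution $\Xi_N(z,z^*,h)$ in $|\xi|\le r/8$. It is holomorphic, it is real when $z^*=\bar z$ and $h$ is real, and $\Xi_N-\Xi_{N-1}=O(e^{-\rho N})$. Lemma 1.3 yields a classical analytic symbol $\sum h^m\Xi^{(m)}$. By (1.4), $\Xi^{(1)}=0$.

By (1.3), $\kappa$ maps the real torus $\{\xi=\Xi^{(0)}(z)\}$ to a Lagrangian torus in the zero set of $q^{(0)}(\cdot,z)$, which is $O(r)$-close to the zero section. In the original variables its actions are $I(0)+2\pi\Xi^{(0)}(z)$, and they are real. So (D) gives

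$$I(z)=I(0)+2\pi\Xi^{(0)}(z).\tag{4.5}$$

Let $\psi_0\in C_0^\infty(]-1,1[)$ equal $1$ on $[-\frac12,\frac12]$, and put

$$\tau(z)=\sum_\eta\psi_0(|K(\eta,z)|/c_1h)\,\tau_\eta(z).$$

On a smaller disc, $\tau$ and each of its derivatives are exponentially small. By Proposition 4.1, $z$ is an eigenvalue precisely when $K(\eta,z)+\tau(z)=0$ for some $\eta\in X$.

The equation $K(\xi,z)+\tau(z)=0$ has a unique real solution $\Xi(z;h)$ in $|\xi|\le r/4$. Together with its derivatives, it is exponentially close to $\Xi_{\lfloor r/8h\rfloor}(z,\bar z,h)$. Thus $z$ is an eigenvalue if and only if $\Xi(z;h)\in\mathcal L$. By (4.5), this is (BS) with

$$\theta=\theta_0+h^{-1}(\Xi-\Xi^{(0)}).$$

The bound (0.4) follows from Lemma 1.3 and $e^{-c/h}\le N!\,(h/c)^N$. This proves 1).

Let $K^{(0)}(\xi,z)=\lim K_N(\xi,z,0)$. Differentiating $K^{(0)}(\Xi^{(0)}(z),z)=0$ shows that $I$ is a local diffeomorphism at $0$ if and only if $\partial_zK^{(0)}(0,0)\ne0$. Assume this. We have $K_N\to K^{(0)}$, uniformly for $|h|<r/4N$. So for large $N$ and small $\xi$, the function $K_N(\xi,\cdot,h)$ is bi-Lipschitz on a fixed small disc and has exactly one zero there. These zeros satisfy the assumptions of Lemma 1.3. With $2\pi\xi=I-I(0)$, they define the analytic symbol $G$, and $G_1=0$ by (1.4). By Rouché's theorem, $K(\eta,\cdot)+\tau_\eta$ has exactly one zero in that disc, exponentially close to the zero of $K(\eta,\cdot)$. This proves 2). $\#$

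## 5. The three-dimensional case.

Choose $\mathbb D$ so small that $f^{-1}(3\overline{\mathbb D})$ is compact and that the analogues of (0.6), (0.7) hold for all level curves over $3\overline{\mathbb D}$. If $\tilde f$ is $C^2$-close to $f$ and $z\in2\overline{\mathbb D}$, then

$$|\tilde f(\xi)-z|\ge c\min(1,\mathrm{dist}(\xi,\tilde f^{-1}(z))).\tag{5.1}$$

Moreover, uniformly for unit vectors $e$ and small $\gamma$,

$$\mathrm{area}\ \tilde f\big(\{\xi\in f^{-1}(3\overline{\mathbb D});\ |e\cdot\nabla\tilde f(\xi)|\le\gamma\}\big)\le C\gamma.\tag{5.2}$$

To see this, let $e_0\cdot\nabla f(\xi_0)=0$. By (0.7) there is a real linear form $\ell$ such that $\xi\mapsto(e\cdot\nabla\tilde f,\ell)\in\mathbf C\times\mathbf R$ is uniformly bi-Lipschitz near $\xi_0$, for $e$ near $e_0$. By compactness, the set of $\xi$ in (5.2) is covered by $O(1/\gamma)$ balls of radius $O(\gamma)$. This gives (5.2).

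We now iterate Proposition 1.2. The matrix of $q^w$ has the entries $\hat q(k,\eta+hk/2)$. Giving them the degree $\lceil|k|\rceil$, we obtain a graded symbol $R_0$ with $\|R_0\|_{2\rho,r}\le\epsilon_0:=C\epsilon$ for $r\le\rho$. Put $\rho_0=2\rho$ and

$$\sigma_j=2^{-j/2}\rho/8,\qquad\rho_{j+1}=\rho_j-2\sigma_j>\rho,\qquad L_j=2^jL_0,$$

$$r_j=16^{-j}(\epsilon_0/\lambda)^{1/2},\qquad\gamma_j=C_0r_j,\qquad\epsilon_{j+1}=4e^{-\sigma_jL_j}\epsilon_j.$$

Here $L_0$ and $C_0$ are large and $\lambda$ is small, all depending only on $f$ and $\rho$. We choose $L_0$ so that $4e^{-\sigma_0L_0}\le2^{-9}$. For small $\epsilon$ we then have

$$\epsilon_j\le\lambda2^{-j}r_j^2,\qquad\epsilon_j=O(r_j^\infty),\qquad L_jr_j\le1/8.$$

Start with $K_0=f$ and $Z_{-1}=2\overline{\mathbb D}$. Given $K_j(\xi,h)$, put $f_j=K_j(\cdot,0)$ and

$$Z_j=\{z\in Z_{j-1};\ |k\cdot\nabla f_j|\ge2\gamma_j|k|\text{ on }f_j^{-1}(z)\text{ for }0<|k|\le L_j\},\qquad\mathcal S_j=f_j^{-1}(Z_j).$$

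These sets are compact, since $f_j$ is a submersion near them. We apply Proposition 1.2 to $K_j+R_j$, with $\mathcal S=\mathcal S_j$, $h_0=r_j^2$ and the parameters of index $j$. The result is $K_j+R_j'$.

Let $G_j$ be the sum of the terms of $R_j'$ of degree $\le L_j$. It is independent of $x$, and it is holomorphic and bounded by $4\epsilon_j$ for $\mathrm{dist}(\xi,\mathcal S_j)<r_j/4$, $|h|<r_j^2$. Let $R_{j+1}$ consist of the remaining terms. Its norm with weight $\rho_{j+1}$ is at most $\epsilon_{j+1}$. Put

$$K_{j+1}=K_j+\psi_jG_j.$$

Here $\psi_j\in C^\infty(\mathbf R^3)$ equals $1$ within distance $r_j/8$ of $\mathcal S_j$, vanishes beyond distance $r_j/6$, and $\partial^\alpha\psi_j=O(r_j^{-|\alpha|})$.

We check that the construction can be continued. Cauchy's inequality gives $\|K_{j+1}-f\|_{C^2}=O(\lambda)$, so (5.1) and (5.2) apply to $f_{j+1}$. By (5.1), $f_{j+1}^{-1}(z)$ lies within $O(\epsilon_j)$ of $f_j^{-1}(z)$. Hence the complex $r_{j+1}$-neighborhood of $\mathcal S_{j+1}$ lies in the $r_j/8$-neighborhood of $\mathcal S_j$. There $K_{j+1}=f+\sum_{i\le j}G_i$ is holomorphic with bounded Hessian, and we regard it as a symbol of degree $0$. Likewise $R_{j+1}$ is defined on the new domains $\mathcal D_N(r_{j+1})$.

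It remains to check the divisors. If $\xi_0\in\mathcal S_j$, $|\xi-\xi_0|<r_j$ and $|h|<r_j^2$, then

$$|\nabla K_j(\xi,h)-\nabla f_j(\xi_0)|\le Cr_j+C\sum_{i<j}\frac{\epsilon_i}{r_i}\frac{r_j^2}{r_i^2}\le C_0r_j=\gamma_j.$$

So $|\Delta_kK_j|\ge\gamma_j|k|$ on $\mathcal D_N(r_j)$ for $0<|k|\le N\le L_j$, as required.

Let $Z'=\bigcap Z_j$ and $Z=Z'\cap\overline{\mathbb D}$. By (5.2),

$$\mathrm{area}\,(2\mathbb D\setminus Z')\le C\sum L_j^3\gamma_j=O(\sqrt\epsilon).$$

Let $J=J(h)$ be the largest $j$ with $r_j\ge h^{1/3}$, and define $K(\xi;h)=K_J(\xi,h)$. For $j<J$, the Taylor remainder of order $m$ in $h$ of $\partial^\alpha(\psi_jG_j)$ is $O(\epsilon_jr_j^{-|\alpha|-2m}h^m)$. Since $\epsilon_j=O(r_j^\infty)$, $K$ has an asymptotic expansion in $C^\infty$, with $K^{(0)}=\lim f_j$. Also $2^{J/2}\ge c(\epsilon)h^{-1/24}$, so for small $h$

$$\epsilon_J\le\exp(-h^{-1/25})\ll\mu.\tag{5.3}$$

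**Proof of Theorem 0.2, 1).** We prove it for $Z'$. Fix $z_0\in Z'$, and let $|z-z_0|<2h^{1/2}$. For $j\le J$, let $X_j$, $\mathrm{supp}\,\chi_j$ and $Y_j$ be the sets of lattice points within distance $r_j/4$, $r_j/8$ and $r_j/16$ of the curve $f_j^{-1}(z_0)$. Let $M_j$ and $M_j'$ be the realizations at radius $r_j$, on $X_j$, of $K_j+R_j$ and $K_j+R_j'$. We compare consecutive members of the chain

$$M'_{-1}:=P_\vartheta,\quad M_0,\quad M_0',\quad M_1,\quad M_1',\quad\dots,\quad M_J.$$

Each of $M'_{j-1},M_j,M'_j$ equals $\mathrm{diag}\,f_j(\eta)+B$, with $|B|_\rho=O(r_j^2+h)$. Outside $Y_j$ we have $|f_j(\eta)-z|\ge r_j/C$, by (5.1). So Lemma 2.2 applies to all three, with $Y_j$, $\chi_j$ and $\delta=r_j/16$.

For the pair $M_j,M_j'$, we take $U$ from Proposition 2.1 and $V=U^{-1}$. Here $\alpha\le3\lambda r_j$. For the pair $M'_{j-1},M_j$, we let $U$ and $V$ be restriction and extension by zero. On the columns in $\mathrm{supp}\,\chi_j$, these two matrices differ only by terms of degree $\ge r_j/8h$.

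Since $r_j/h\ge h^{-2/3}$, in both cases the operator bounds of Lemma 2.3 hold with

$$b_j=e^{3\lambda r_j/h},\qquad\tau_j=e^{-\rho r_j/32h}.$$

The last matrix is $M_J=\mathrm{diag}\,K(\eta;h)+O(\epsilon_J)$. By (5.3), its resolvent has norm $\le2/\mu\le b_J$ when $z\notin\mathcal B$. We now apply Lemma 2.3, 1) backwards along the chain. At level $j$ the resolvent bound is

$$R\le b_J\prod_{i=j}^J(4b_i^3)^2\le e^{C\lambda r_j/h}.$$

For small $\lambda$, the quantity $\tau_jb_j^{11}R^3$ is therefore exponentially small, and the induction continues down to $P_\vartheta$. Hence $P_\vartheta-z$ is invertible for $z\notin\mathcal B$.

Only $O(h^{-3})$ of the points $K(\eta;h)$ lie near $2\overline{\mathbb D}$. So a component of $\mathcal B$ within $h^{1/2}$ of $z_0$ has diameter and perimeter $O(h^{-3}\mu)$, and the corresponding $\eta$ belong to $X_J$. For $M_J$, the number of eigenvalues in the component equals the number of these $\eta$, by (5.3). Lemma 2.3, 2) carries this number along the chain. $\#$

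**Proof of 2).** If $K^{(0)}(\xi)\in Z$, then $\mathrm{dist}(\xi,\mathcal S_j)=O(\epsilon_j)$ by (5.1). Let $\kappa_j$ be the transformation (1.3) at step $j$. The maps $x\mapsto\kappa_0\circ\dots\circ\kappa_j(x,\xi)$ are defined for $|\mathrm{Im}\,x|<\rho$ and are $O(\lambda)$-close to $(x,\xi)$. A subsequence converges to an embedding of the real torus, on which $f+q=K^{(0)}(\xi)$. By exactness, the pullback of the canonical 1-form is closed, with periods $2\pi\xi$. $\#$

**Proof of 3).** It suffices to consider sequences with $\epsilon\to0$ and $h<h(\epsilon)$. Let $X=\mathcal L\cap f^{-1}(2\mathbb D)$. With respect to $X$ and its complement, write

$$P_\vartheta=\begin{pmatrix}M&B_{12}\\B_{21}&M_{\rm out}\end{pmatrix}.$$

Let $P^t$ be obtained by multiplying $B_{12}$ and $B_{21}$ by $t\in\mathbf C$, where $|t|\le\epsilon^{-1/4}$. Let $Z''$ consist of the points of $Z'$ at distance $\ge C\sqrt\epsilon$ from the boundary of $2\mathbb D$, with $C$ large. For $z_0\in Z''$ we have $X_0\subset X$. Since $\epsilon^{3/4}\ll r_0$, the first comparison in the chain also works for $P^t$. So 1) holds for $P^t$ near $Z''$.

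Apart from $O(\sqrt\epsilon\,h^{-3})$ exceptions, the points $\eta\in X$ have $K(\eta;h)$ within $h^{1/2}$ of $Z''$. Indeed, for any other $\eta$, $K^{(0)}$ maps the lattice cube at $\eta$ outside $Z''$, and $K^{(0)}$ is a submersion with uniform bounds.

Take $t=0$, and note that $M_{\rm out}$ has no spectrum near $Z''$. It follows that all but $O(\sqrt\epsilon\,h^{-3})$ of the $\#X$ eigenvalues of $M$ can be paired with the numbers $f(\eta)$, up to errors $O(\epsilon)$. Let $\nu$ be the image under $f$ of Lebesgue measure on $f^{-1}(2\mathbb D)$, and let $u$ be its logarithmic potential. Then $h^3\log|\det(M-z)|\to u$ in $L^1_{\rm loc}$.

On a compact subset of $2\mathbb D$, put

$$\Delta_t(z)=\det\big(M-z-t^2B_{12}(M_{\rm out}-z)^{-1}B_{21}\big).$$

The zeros of $\Delta_t$ are the eigenvalues of $P^t$, with multiplicities. For $z\in Z''\setminus\mathcal B$, the polynomial $t\mapsto\Delta_t(z)$ has degree $O(h^{-3})$ and no zeros in $|t|\le\epsilon^{-1/4}$. Hence $h^3\log|\Delta_1/\Delta_0|=O(\epsilon^{1/4})$ there, and $h^3\log|\Delta_1|\to u$ in measure.

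These functions are subharmonic and locally uniformly bounded above. By [Hö, Theorem 4.1.9] they converge in $L^1_{\rm loc}(2\mathbb D)$. Taking Laplacians, we see that $h^3$ times the number of eigenvalues in $\mathbb D$ tends to $\nu(\mathbb D)$. The eigenvalues described by 1) already account for $\nu(\mathbb D)-O(\sqrt\epsilon)$. $\#$

## 6. Examples.

**Proof of Theorem 0.3, 1).** Let $g=(1+x^2+\xi^2)^{-1}$ on $\mathbf R^2$, and put

$$p=g(x_1,\xi_1)+ig(x_2,\xi_2)-\tfrac{1+i}2-z.$$

The assumptions hold, the Poisson bracket vanishes, and $\Sigma$ is a product of two circles.

By Mehler's formula, the Weyl quantization of $e^{-t(x^2+\xi^2)}$ has the eigenvalue $(1-th)^k(1+th)^{-k-1}$ on the $k$-th Hermite function. Multiply by $e^{-t}$ and integrate over $t>0$. The part $t>1/h$ is $O(e^{-1/h})$. In the remaining part, substitute $th=\tanh u$ and $\tau=\tanh u+Eu$, where $E=(2k+1)h$. The $k$-th eigenvalue of $g^w$ becomes

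$$h^{-1}\int_0^\infty e^{-\tau/h}b_E(\tau)\,d\tau+O(e^{-1/h}),\qquad b_E(\tau)=\frac d{d\tau}\arcsin(\tanh u(\tau)).$$

Its asymptotic expansion is $\sum b_E^{(j)}(0)h^j$, with real coefficients and $b'_E(0)=0$.

The actions are $I=\pi(E_1,E_2)$. Comparing the first two orders with (0.5) identifies the two lattices of actions. These lattices become dense as $h\to0$, so by induction

$$G_j(I)=b_{E_1}^{(j)}(0)+ib_{E_2}^{(j)}(0),\qquad j\ge1.$$

Suppose that $(|b_E^{(j)}(0)|/j!)^{1/j}\to0$. Then $b_E$ is entire, and so is $w=\tanh u=\sin\int_0^\tau b_E$. But

$$(1+E-w^2)\,w'=1-w^2,$$

so $w$ is non-constant and omits both values $\pm\sqrt{1+E}$. This contradicts Picard's theorem. $\#$

For the other two statements we use the operator $H(b)=(hD_t+b)^2+\epsilon(1-\cos t)$ on $\mathbf R/2\pi\mathbf Z$.

**Lemma 6.1.** *There is $c>0$ such that, for each fixed $\epsilon>0$, there is $E_0(h)=O(h)$ with the following property. For all complex $b$ with $|\mathrm{Im}\,b|\le c\sqrt\epsilon$, $H(b)$ has an eigenvalue $E_0(h)+O(h^\infty)$, uniformly in $b$.*

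**Proof.** By scaling we may take $\epsilon=1$. The eigenvalues are the roots of $\Delta(E)=2\cos(2\pi b/h)$, where $\Delta$ is Hill's discriminant. It is entire of order $1/2$. Its zeros $E_0<E_1<\dots$ are the eigenvalues of $H(h/4)$, so $E_j\ge h^2j^2/C$.

We use the following standard facts [Ha], [Si]: $E_0=O(h)$, $E_1-E_0\ge h/C$, and the lowest band has width $O(e^{-c_0/h})$ for some $c_0>0$. They give $\sum_{j\ge1}(E_j-E_0)^{-1}=O(h^{-2})$. By Hadamard's factorization,

$$\Delta(E)=\Delta'(E_0)(E-E_0)(1+O(h)),\qquad|E-E_0|\le h^3.$$

At a band edge $|\Delta|=2$, so $|\Delta'(E_0)|\ge e^{c_0/h}/C$. If $2\pi|\mathrm{Im}\,b|\le c_0/2$, Rouché's theorem gives a root $E_0+O(e^{-c_0/2h})$. $\#$

**Proof of Theorem 0.3, 2) and 3).** Let

$$f(\xi)=\sum_{j=1}^nc_j(\xi_j+i)^2-z_*,\qquad c_j=1+ij.$$

This function is proper. For $0\neq k\in\mathbf Z^n$, put

$$a=\sum c_jk_j^2,\qquad b=\frac{k\cdot\nabla f}{2a},\qquad g=f-ab^2,\qquad V=a(1-\cos k\cdot x).$$

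Then $b(\xi+tk)=b(\xi)+t$ and $g(\xi+tk)=g(\xi)$. On the span of the exponentials with frequencies in $\eta+h\mathbf Zk$, the operator $f(hD)+\epsilon V$ acts as $g(\eta)+aH(b(\eta))$.

We claim that the rule fails at $z=g(\xi)$ whenever $\xi$ is real and $|\mathrm{Im}\,b(\xi)|\le c\sqrt\epsilon$. Take $\vartheta=\xi/h+tk$ with $0\le t\le1$. By Lemma 6.1, $P_\vartheta$ has an eigenvalue $z_h+O(h^\infty)$, where $z_h=z+aE_0(h)=z+O(h)$ does not depend on $t$. If the rule held, then for each $t$ there would be $m\in\mathbf Z^n$ with

$$|K(\xi+hm+htk;h)-z_h|\le h^{2n+4}.\tag{6.1}$$

Only $O(h^{-n})$ values of $m$ can occur. Since $(k\cdot\nabla)^2\mathrm{Re}\,f=2|k|^2$ and $\|K-f\|_{C^2}\le1$, the second $t$-derivative of $\mathrm{Re}\,K$ in (6.1) is $\ge h^2|k|^2$. So for each $m$, (6.1) holds only on a set of $t$ of measure $O(h^{n+1})$. For small $h$ these sets cannot cover $[0,1]$. This proves the claim.

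Let $n=3$. By Sard's theorem we can choose $z_*$ so that (0.6) holds. A tangent vector $e\neq0$ satisfies $\sum c_je_j(\xi_j+i)=0$, so it has at least two non-zero components. Hence the vectors $(e_j)$ and $(je_j)$ are independent, which is (0.7).

By (0.7) and the implicit function theorem, $e\cdot\nabla f$ has a zero near the curve for every $e$ close to a tangent vector. So for a given $\mathbb D$ there are $k\in\mathbf Z^3\setminus\{0\}$ and a regular point $\xi_*$ of $f$ with $b(\xi_*)=0$ and $f(\xi_*)\in\mathbb D$. At $\xi_*$ we have $dg=df$, with kernel $\mathbf Rk$. Thus $g$ restricts to a local diffeomorphism on the plane $\mathrm{Re}\,b=0$. It maps the part of the strip $|\mathrm{Im}\,b|\le c\sqrt\epsilon$ near $\xi_*$ onto a subset of $\mathbb D$ of area $\ge\sqrt\epsilon/C$. This proves 2).

Let $n\ge4$ and $k=(1,1,0,\dots,0)$. The equation $b=0$ determines real values of $\xi_1$ and $\xi_2$. On this affine subspace,

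$$g=f=\mathrm{const}+\sum_{j\ge3}c_j(\xi_j+i)^2,$$

and the image of this map has interior points. By Sard's theorem we can choose $z_*$ so that $0$ is such an interior point and also a regular value of $f$. The claim then applies to every $z$ in a disc around $0$. This proves 3). $\#$
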